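\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\La}{\Lambda}
\newcommand{\ol}{\overline}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\av}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title{Three rational caustics locally determine the disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

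\begin{abstract}
We show that the disk is locally determined among smooth convex billiard tables by finitely many rational caustics. Namely, a table which is $C^8$-close to a disk and has caustics of periodic orbits with rotation numbers $1/2$, $1/3$ and $1/4$ is a disk. No symmetry or analyticity is assumed. This follows from an inequality which bounds the distance to the disk in terms of the lengths of the orbits of periods $2$, $3$ and $4$. The exponent in this inequality tends to the optimal one as the smoothness increases, and no such inequality holds if one of the three periods is omitted.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\Omega$ be a convex plane domain with smooth boundary of positive curvature. The billiard map of $\Omega$ acts on the cylinder of oriented lines meeting $\Omega$. We say that $\Omega$ has a {\bf $1/q$-caustic} if this map has a non-contractible invariant closed curve consisting of $q$-periodic points of rotation number $1/q$. Such curves are also called integrable rational caustics, or resonant caustics. A $1/2$-caustic exists exactly when $\Omega$ has constant width. Ellipses have $1/q$-caustics for all $q\ge 3$, and disks have them for all $q\ge 2$.

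The {\bf Birkhoff conjecture} predicts that a table with sufficiently many caustics is an ellipse. Avila, De Simoi and Kaloshin \cite{ADK} proved this for tables near the disk having $1/q$-caustics for all $q\ge 3$, and Kaloshin and Sorrentino \cite{KS} did so near any ellipse. Other infinite families of rational caustics are treated in \cite{HKS,Ko,H}. Non-local results for tables with a foliation by invariant curves are given in \cite{B,BM2} and in the recent preprint \cite{O}. All these theorems assume infinitely many caustics. On the other hand, for each $q$ the tables with a $1/q$-caustic form an infinite dimensional family \cite{BZ}, although for $q\ge 3$ only the disks among them have rotational symmetry of order $q$ \cite{BTs}.

This leaves the question whether {\bf finitely many} rational caustics can be enough. For the disk, Tabachnikov conjectured that they are, and more precisely that a nearly circular table of constant width with a $1/3$-caustic is a disk (see \cite{KK}, Section 2). J. Zhang \cite{Z} obtained such a statement for a class of symmetric analytic deformations of the circle with prescribed Fourier decay. Kaloshin and Koudjinan \cite{KK} derived the second order condition for general deformations (see Remark \ref{kk}). Koudjinan and Ram\'irez-Ros \cite{KR} developed perturbation theory to all orders for a single caustic, and listed the simultaneous preservation of several caustics as an open problem.

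In this paper we answer the question affirmatively for the disk, using the three rotation numbers $1/2$, $1/3$, $1/4$. The difficulty is that linearization cannot give such a result. To first order, a $1/q$-caustic only kills the Fourier harmonics of the perturbation which are divisible by $q$ \cite{R}. So for any finite set of caustics the linearized problem has an infinite dimensional space of solutions. We show that the nonlinear terms force the perturbation to be close to a single harmonic, whose frequency $m$ is not bounded a priori. We then find an obstruction of fourth order which is nonzero for every possible $m$.

\subsection{Summary of the main results}
Let $h$ be the support function of $\Omega$, and let $\Delta_q$ be the difference between the largest and the smallest length of a $q$-periodic orbit of rotation number $1/q$. We prove the following statements.

1. A table with $\norm{h}_{C^8}\le M$ which is sufficiently close to the unit disk in the Hausdorff metric (depending on $M$) and has $1/q$-caustics for $q=2,3,4$ is a disk (Corollary \ref{maincor}).

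2. More precisely, let $k\ge 8$ and $\norm{h}_{C^k}\le M$, and normalize the table by a dilation and a translation. If $\rho=\max|h'|$ is small enough, then
$$
\max(\Delta_2,\Delta_3,\Delta_4)\ge \rho^{\,4+\frac{7}{k-1}}
$$
(Theorem \ref{main}). The exponent cannot be made smaller than $4$, even for analytic tables (Proposition \ref{four}).

3. If one of $\Delta_2,\Delta_3,\Delta_4$ is omitted, then this inequality fails with every exponent (Proposition \ref{pairs}).

Thus Tabachnikov's conjecture is true once the $1/4$-caustic is added to its hypotheses. We do not decide the conjecture in its original form with two caustics; by 3, it cannot be proved by perturbation theory of any finite order.

\subsection{Structure of the paper}
In Section 2 we reduce the search for $q$-periodic orbits to the study of a function of one variable, and compute its expansion up to fourth order. Here we use the generating function of Bialy and Mironov \cite{BM1}, as is done in \cite{KR}.

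In Section 3 we state and prove the main theorem. To control the unbounded frequency, we interpolate between a small low norm and a bounded high norm, a device used in this subject in \cite{ADK}.

In Section 4 we give the examples which show that the result is sharp.

\section{The reduced action near the disk}

\subsection{Periodic orbits}
By a {\bf table} we mean a convex domain whose support function $h=1+f$ is a $C^8$ function on $\R/2\pi\Z$ with $h+h''>0$. We write $\norm{g}$ for the maximum of $|g|$, and $\osc g=\max g-\min g$ for real $g$.

An oriented line is determined by the angle $\varphi$ of its right normal and its signed distance $p$ from the origin. We use the following description of the billiard map (\cite{BM1}; see also \cite{BTa}, Proposition 2.1 and Theorem 2.2, and \cite{KR}, Section 2). The line $(\varphi,p)$ is reflected into the line $(\varphi_1,p_1)$ if and only if
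\begin{equation}\label{refl}
p=h(\psi)\cos\alpha-h'(\psi)\sin\alpha,\qquad
p_1=h(\psi)\cos\alpha+h'(\psi)\sin\alpha,
\end{equation}
where $\psi=\frac12(\varphi+\varphi_1)$ and $\alpha=\frac12(\varphi_1-\varphi)\in(0,\pi)$. Hence the $q$-periodic orbits of rotation number $1/q$ are the critical points of the action
\begin{equation}\label{action}
\sum_{j\in\Z/q}2h(\psi_j)\sin\alpha_j,\qquad
\psi_j=\frac{\varphi_j+\varphi_{j+1}}2,\quad \alpha_j=\frac{\varphi_{j+1}-\varphi_j}2,
\end{equation}
on the set of increasing sequences with $\varphi_{j+q}=\varphi_j+2\pi$. The critical value is the length of the orbit.

Fix $q\ge2$ and set $\delta=\pi/q$, $t=\cot\delta$. Let $\av{\cdot}$ be the average over $j\in\Z/q$. Every sequence as above can be uniquely written as
$$
\varphi_j=\theta_j-\delta+x_j,\qquad \theta_j=\theta+2j\delta,\qquad \av{x}=0 .
$$
Then $\psi_j=\theta_j+y_j$ and $\alpha_j=\delta+d_j$, where $y_j=\frac12(x_j+x_{j+1})$ and $d_j=\frac12(x_{j+1}-x_j)$. The action \eqref{action} equals $2q\sin\delta\cdot(1+\Phi)$, where
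\begin{equation}\label{Phi}
\Phi(\theta,x)=\av{\big(1+f(\theta_j+y_j)\big)(\cos d_j+t\sin d_j)}-1 .
\end{equation}
The map $x\mapsto d$ is an automorphism of the space of sequences with zero average. So for $f=0$ the point $x=0$ is a nondegenerate critical point of $\Phi(\theta,\cdot)$. Therefore, if $f$ is small in $C^2$, this function has a unique critical point $x(\theta)$ in a fixed neighborhood of $0$.

\begin{definition}
The {\bf reduced action} $A_q=A_q(f)$ is the function $\theta\mapsto\Phi(\theta,x(\theta))$.
\end{definition}

Clearly, $A_q$ has period $2\pi/q$, and the map $f\mapsto A_q(f)$ commutes with shifts of $\theta$.

\begin{lemma}\label{basic}
Let $f,\tilde f$ be sufficiently small in $C^2$.

(i) We have $\Delta_q=2q\sin\delta\cdot\osc A_q$. If the table has a $1/q$-caustic, then $\Delta_q=0$.

(ii) We have $A_2(\theta)=\frac12(f(\theta)+f(\theta+\pi))$.

(iii) We have $\norm{A_q(f)-A_q(\tilde f)}\le \norm{f-\tilde f}/\sin\delta$. If $f-\tilde f$ is a linear combination of $\cos\theta$ and $\sin\theta$, then $A_q(f)=A_q(\tilde f)$.
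\end{lemma}

\begin{proof}
(i) By \eqref{refl}, along an orbit we have $\cos\alpha_{j+1}-\cos\alpha_j=O(\norm{f}_{C^1})$. For a $q$-periodic orbit of rotation number $1/q$ we also have $\sum\alpha_j=\pi$. So all $\alpha_j$ are close to $\delta$, and $x$ is small. Thus these orbits are exactly the points $(\theta,x(\theta))$ with $A_q'(\theta)=0$, which gives the formula for $\Delta_q$. When we go around a $1/q$-caustic, the coordinate $\theta$ of the orbit varies continuously and changes by $\pm2\pi$. Hence $A_q'=0$ identically.

(ii) For $q=2$ we have $t=0$, $y=0$ and $d_1=-d_0$, so $x(\theta)=0$.

(iii) The derivative of $A_q$ in the direction of a function $g$ is $\av{g(\psi_j)\sin\alpha_j}/\sin\delta$. This gives the estimate. For $g=e^{i\theta}$ the sum telescopes, since $2ie^{i\psi_j}\sin\alpha_j=e^{i\varphi_{j+1}}-e^{i\varphi_j}$.
\end{proof}

\subsection{The Taylor expansion}
Let $A_q^{(l)}=A^{(l)}_q(f)$ be the coefficient of $\lambda^l$ in the Taylor expansion of $A_q(\lambda f)$ at $\lambda=0$. We need estimates which keep track of the frequency of $f$. For $\La\ge1$ set
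$$
|g|_s=\norm{g}+\sum_{j=1}^s\La^{1-j}\norm{g^{(j)}} .
$$
In particular, $|g|_1$ is the $C^1$ norm. The notations $X\lesssim Y$ and $X=O(Y)$ mean that $|X|\le CY$ with $C$ independent of $\La$, of $\theta$, and of the small parameter $\rho$ below. We write $X\asymp Y$ if $X\lesssim Y\lesssim X$.

\begin{lemma}\label{remainder}
Suppose that $|f|_8\lesssim\rho$ and that $\rho\La$ is sufficiently small. Then
$$
\norm{\partial_\lambda^l\partial_\theta^jA_q(\lambda f)}\lesssim\rho^l\La^{l+j-2}
\qquad\text{for }\ |\lambda|\le1,\quad l\ge2,\quad l+j\le6 .
$$
\end{lemma}

\begin{proof}
Write the function \eqref{Phi} for $\lambda f$ as $\Phi_0(x)+\lambda\Phi_1(\theta,x)$. In the variables $\xi=\La x$, $s=\La\theta$, $\mu=\rho\La\lambda$, the equation for its critical point is
$$
P(\xi)+\mu Q(s,\xi)=0,\qquad P=\La\,\nabla_x\Phi_0(\xi/\La),\quad Q=\rho^{-1}\nabla_x\Phi_1(s/\La,\xi/\La).
$$
For $|\xi|\le1$ the derivatives of $P,Q$ of orders $0,\dots,7$ are uniformly bounded. Moreover, $P(0)=0$, and $P'(0)$ is a fixed invertible operator. By the implicit function theorem, the solution $\xi(\mu,s)$ has uniformly bounded derivatives of order $\le7$ for small $\mu$. Now $\partial_\lambda A_q(\lambda f)=\Phi_1(\theta,x)$, so
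$$
\partial_\lambda^2A_q(\lambda f)=\nabla_x\Phi_1\cdot\partial_\lambda x=\rho^2\,Q\cdot\partial_\mu\xi .
$$
It remains to use that $\partial_\lambda=\rho\La\,\partial_\mu$ and $\partial_\theta=\La\,\partial_s$.
\end{proof}

Let us compute the first four coefficients. Fix $\theta$ and regard $f,f',\dots$ as the sequences $f(\theta_j),f'(\theta_j),\dots$ indexed by $j\in\Z/q$. Let $\Pi$ be the operator which subtracts from a sequence its average. Let $J$ be the operator which kills constants and multiplies the sequence $e^{2iaj\delta}$ by $-i\cot a\delta$ for $a\notin q\Z$. Then $J$ is real and skew-adjoint, and $y=Jd$. Set
\begin{gather*}
D=t\,\Pi f-Jf',\qquad Y=JD,\\
E=\Pi\big(-\tfrac12tD^2+tf'Y-fD\big)-J\big(f''Y+tf'D\big).
\end{gather*}

\begin{lemma}\label{coeffs}
We have $A_q^{(1)}=\av f$, $A_q^{(2)}=\frac12\av{D^2}$, and
\begin{align}
A_q^{(3)}&=\av{-\tfrac16tD^3+\tfrac12f''Y^2+tf'YD-\tfrac12fD^2},\label{A3}\\
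A_q^{(4)}&=\av{\tfrac1{24}D^4+\tfrac16f'''Y^3+\tfrac12tf''Y^2D-\tfrac12f'YD^2-\tfrac16tfD^3}+\tfrac12\av{E^2}.\label{A4}
\end{align}
\end{lemma}

\begin{proof}
Expand \eqref{Phi} by total degree in $(f,d)$. The term of degree $1$ is $\av f$, and the term of degree $2$ is
$$
\av{-\tfrac12d^2+f'Jd+tfd}=\tfrac12\av{D^2}-\tfrac12\av{(d-D)^2}.
$$
The terms of degree $3$ and $4$ are the right hand side of \eqref{A3} and the first average in \eqref{A4}, with $D,Y$ replaced by $d,Jd$. The gradient of the term of degree $3$ at $d=D$, on the space of sequences with zero average, is $E$. So the critical point for $\lambda f$ is $d=\lambda D+\lambda^2E+O(\lambda^3)$. Substituting it into $\Phi$, we get the result.
\end{proof}

The first and second order terms are known; see \cite{R} and \cite{KR}, Theorem 1.

Each monomial of \eqref{A3} contains at most one factor $f''$. Each monomial of \eqref{A4} contains either one factor $f'''$ and no $f''$, or no $f'''$ and at most two factors $f''$. All other factors are values of $f$ and $f'$. Thus we get

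\begin{corollary}\label{lip}
If $|f|_3,|\tilde f|_3\lesssim\rho$, then
$$
|A_q^{(3)}(f)-A_q^{(3)}(\tilde f)|_1\lesssim\rho^2\La^2|f-\tilde f|_3,\qquad
\norm{A_q^{(4)}(f)-A_q^{(4)}(\tilde f)}\lesssim\rho^3\La^2|f-\tilde f|_3 .
$$
\end{corollary}

\subsection{The case of a single harmonic}
Define the polynomials
$$
a(n)=\frac{(n-1)^3(3n+10)}{54},\qquad b(n)=\frac{(n-1)^4(6-4n-n^2)}{6}.
$$

\begin{lemma}\label{wave}
Let $q\in\{3,4\}$, $n\in\R$, $z\in\C$ and $z_j=ze^{2ij\delta}$. Suppose that at a given point $\theta$ we have $f^{(s)}(\theta_j)=2\re((in)^sz_j)$ for all $j$ and $0\le s\le3$. Then at this point
\begin{align*}
A_3^{(3)}&=2a(n)\re z^3,\qquad A_3^{(4)}=\tfrac1{27}(n-1)^4(7n+10)|z|^4 &&\text{if } q=3,\\
A_4^{(4)}&=(n-1)^4(\tfrac32-n^2)|z|^4+2b(n)\re z^4 &&\text{if } q=4 .
\end{align*}
\end{lemma}

\begin{proof}
Let $\nu=n-1$. Then $D_j=-t\nu(z_j+\ol z_j)$ and $Y_j=it^2\nu(z_j-\ol z_j)$. The average of a monomial $z_j^r\ol z_j^s$ is $z^r\ol z^s$ if $q$ divides $r-s$, and is zero otherwise. Recall that $t^2=\frac13$ for $q=3$ and $t=1$ for $q=4$.

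The coefficient of $z_j^3$ inside the average \eqref{A3} is
$$
\tfrac16t^4\nu^3+\tfrac12t^4n^2\nu^2+t^4n\nu^2-\tfrac12t^2\nu^2,
$$
which equals $a(n)$ for $q=3$. The coefficient of $|z_j|^4$ inside the first average of \eqref{A4} is
$$
\tfrac14t^4\nu^4-t^6n^3\nu^3+t^6n^2\nu^3-t^4n\nu^3+t^4\nu^3=-\nu^4\big(\tfrac34t^4+t^6n^2\big).
$$
For $q=4$, the coefficient of $z_j^4$ there is
$$
\tfrac1{24}\nu^4-\tfrac16n^3\nu^3-\tfrac12n^2\nu^3+\tfrac12n\nu^3+\tfrac16\nu^3=\nu^4\big(\tfrac1{24}-\tfrac16(n^2+4n+1)\big).
$$
Finally, $E_j=\kappa(z_j^2+\ol z_j^2)$, where
$$
\kappa=\nu\big(t-\tfrac12t^3\nu-t^3n+t^2n(n+1)\cot2\delta\big).
$$
For $q=3$ we get $\kappa=-t^3\nu^2(n+\frac72)$ and $\frac12\av{E^2}=\kappa^2|z|^4$. For $q=4$ we get $\kappa=-\frac32\nu^2$ and $\frac12\av{E^2}=\kappa^2(|z|^4+\re z^4)$. Adding these contributions, we obtain the stated formulas.
\end{proof}

\begin{example}
Here is a geometric check. Let $q=4$, $n=-1$, $\theta=0$ and $z=s/2$ with $s$ real. The jets in Lemma \ref{wave} are those of four mirrors lying on unit circles: the left and right ones are centered at $(s,0)$, and the top and bottom ones at $(-s,0)$. Two vertices of the orbit are $(s\pm1,0)$. The other two are the points where an ellipse with these foci touches the second circle. The major semiaxis $R$ of this ellipse satisfies $R^2=1+(1-4s^2)^{-1}$, and the orbit has length $4R$. So $A_4=R/\sqrt2-1=s^2+\frac72s^4+\dots$, in agreement with the lemma.
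\end{example}

\section{Rigidity of the disk}

\subsection{The main theorem}
Call a table {\bf normalized} if the Fourier coefficients of $f=h-1$ with indices $0,\pm1$ vanish. Any table can be normalized by a dilation and a translation. The only normalized disk is given by $f=0$.

\begin{theorem}\label{main}
For every integer $k\ge8$ and every $M>0$ there is $\rho_0>0$ with the following property. If a normalized table satisfies $\norm{h}_{C^k}\le M$ and $\rho:=\norm{h'}\le\rho_0$, then
$$
\max(\Delta_2,\Delta_3,\Delta_4)\ge\rho^{\,4+\frac7{k-1}} .
$$
\end{theorem}

We will repeatedly use the Landau--Kolmogorov inequality for periodic functions:
\begin{equation}\label{LK}
\norm{g^{(j)}}\le C_s\norm{g}^{1-j/s}\norm{g^{(s)}}^{j/s},\qquad 0\le j\le s .
\end{equation}
It shows that a function which is bounded in $C^8$ and small in $C^0$ is small in $C^2$. So Theorem \ref{main} and Lemma \ref{basic}(i) imply

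\begin{corollary}\label{maincor}
For every $M>0$ there is $\varepsilon>0$ such that any table with $\norm h_{C^8}\le M$ and $\norm{h-1}\le\varepsilon$ which has $1/q$-caustics for $q=2,3,4$ is a disk.
\end{corollary}

The rest of this section is devoted to the proof of Theorem \ref{main}.

\subsection{The equations}
Assume that the theorem is false. Then there is a sequence of normalized tables with $\norm h_{C^k}\le M$ and $0<\rho\to0$ which violate the inequality. We omit the index of the sequence; all asymptotic notation refers to this sequence and is uniform in $\theta$. Set
$$
\La=\rho^{-1/(k-1)},\qquad \eta=\rho^4\La^{-7}=\rho^{\,4+\frac{7}{k-1}} .
$$
By \eqref{LK} applied to $f'$, and by Lemma \ref{basic}(i), we have
\begin{equation}\label{standing}
\La\to\infty,\quad \rho\le\La^{-7},\quad \norm{f'}\asymp\rho,\quad |f|_8\lesssim\rho,\quad \osc A_q\lesssim\eta\quad(q=2,3,4).
\end{equation}
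Another consequence of \eqref{LK} is that for any function $g$ and any $0<\tau\le1$,
\begin{equation}\label{interp}
|g|_8\lesssim\rho,\quad |g|_1\lesssim\rho\tau\quad\Longrightarrow\quad |g|_3\lesssim\rho\tau^{5/7}.
\end{equation}

By Lemma \ref{basic}(ii), the $\pi$-periodic part of $f$ is $O(\eta)$. Its derivative is then $O(\sqrt\eta)=o(\rho)$. By Lemma \ref{basic}(iii), removing this part preserves \eqref{standing}. So from now on we assume that
$$
f(\theta+\pi)=-f(\theta).
$$

We say that a function $g$ has {\bf class} $s\in\Z/12$ if $g(\theta+\frac\pi6)=e^{is\pi/6}g(\theta)$, i.e., if all its harmonics are congruent to $s$ modulo $12$. Let $[g]_s$ be the component of class $s$ of a function $g$. It is a linear combination of twelve shifts of $g$, so the projection $g\mapsto[g]_s$ is bounded in all our norms. We have
$$
f=2\re(u+v+w),\qquad u=[f]_1,\quad v=[f]_5,\quad w=[f]_9 .
$$
Consider the operator
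$$
Lg=g+ig'=ie^{i\theta}(e^{-i\theta}g)' .
$$
It multiplies $e^{in\theta}$ by $1-n$. From the second expression for $L$ we see that
\begin{equation}\label{Linv}
|g|_1\asymp\norm{Lg}\quad\text{if $g$ does not contain the harmonic $e^{i\theta}$.}
\end{equation}
This applies to $u,v,w$, since the table is normalized.

\begin{lemma}\label{equations}
We have
\begin{gather}
|2\re w+A_3^{(3)}|_1=o(\rho^3),\label{E1}\\
|Lu+Lv+Lw|^2+A_4^{(4)}={\rm const}+O(\eta),\label{E2}\\
|Lu+L\ol v|^2+3A_3^{(4)}={\rm const}+O(\eta).\label{E3}
\end{gather}
Here $|A_3^{(3)}|_1\lesssim\rho^3\La^2$ and $\norm{A_q^{(4)}}\lesssim\rho^4\La^2$.
\end{lemma}

\begin{proof}
The harmonics of $f$ congruent to $1$ modulo $4$ add up to $u+v+w$, and those congruent to $1$ modulo $3$ add up to $u+\ol v$. So Lemma \ref{coeffs} gives
$$
A_4^{(2)}=|Lu+Lv+Lw|^2,\qquad A_3^{(1)}=2\re w,\qquad A_3^{(2)}=\tfrac13|Lu+L\ol v|^2 .
$$
We have $A_q(f)(\theta+\pi)=A_q(-f)(\theta)$. Hence by Lemma \ref{remainder} the $\pi$-periodic part of $A_q$ equals $A_q^{(2)}+A_q^{(4)}+O(\rho^6\La^4)$. Since $\rho^6\La^4\le\eta$, we obtain \eqref{E2} and \eqref{E3}.

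In the same way, the $\pi$-antiperiodic part $F$ of $A_3$ satisfies
$$
|F-A_3^{(1)}-A_3^{(3)}|_1\lesssim\rho^5\La^4=o(\rho^3).
$$
We know that $\norm F\lesssim\eta$. Also $\norm{F'''}\lesssim\rho\La^2+\rho^2\La^3\lesssim\rho\La^2$, by Lemma \ref{remainder} with $l=2$. So \eqref{LK} gives $\norm{F'}\lesssim\eta^{2/3}(\rho\La^2)^{1/3}=\rho^3\La^{-4}$, which proves \eqref{E1}. The last statement is Corollary \ref{lip} with $\tilde f=0$.
\end{proof}

\begin{lemma}\label{dichotomy}
After passing to a subsequence, we can denote the functions $u,v$, in one of the two orders, by $g,g_*$ so that
\begin{equation}\label{dom}
|Lg|^2=r^2+O(\rho^4\La^2),\qquad |g_*|_1+|w|_1\lesssim\rho^3\La^2,
\end{equation}
where $r\asymp\rho$ does not depend on $\theta$.
\end{lemma}

\begin{proof}
The bound for $w$ follows from \eqref{E1}. Then \eqref{E2} gives $|Lu+Lv|^2=r^2+O(\rho^4\La^2)$, where $r=\norm{Lu+Lv}\asymp\rho$ by \eqref{Linv}. The components of classes $0$ and $4$ of this relation are
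$$
|Lu|^2+|Lv|^2=r^2+O(\rho^4\La^2),\qquad Lv\cdot\ol{Lu}=O(\rho^4\La^2).
$$
Therefore $(|Lu|^2-|Lv|^2)^2=r^4(1+o(1))$, and $|Lu|^2-|Lv|^2$ does not change sign. So one of the functions $|Lu|$, $|Lv|$ is everywhere at least $r/2$, and the other one is $O(\rho^3\La^2)$. It remains to apply \eqref{Linv}.
\end{proof}

We refer to $g=u$ as {\bf Case I} and to $g=v$ as {\bf Case II}. In both cases we set $G=Lg$.

\subsection{Reduction to a single harmonic}
So far we know that $G$ has almost constant modulus. We now show that its argument is almost linear.

\begin{proposition}\label{single}
There is a function $z=ce^{im\theta}$ with $m\in\Z$, $m\ne1$, such that
$$
|g-z|_1\lesssim\rho\La^{-3},\qquad |m|\lesssim\La,\qquad |mc|\asymp\rho .
$$
Here $m\equiv1 \pmod{12}$ in Case I, and $m\equiv5\pmod{12}$ in Case II.
\end{proposition}

\begin{proof}
{\it Case I.} Here the components of class $0$ of the quadratic terms in \eqref{E2} and \eqref{E3} are both equal to $|G|^2+O(\rho^6\La^4)$. Therefore
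\begin{equation}\label{diff}
\big[A_4^{(4)}-3A_3^{(4)}\big]_0={\rm const}+O(\eta).
\end{equation}
Since $\rho^2\La^2\le\La^{-12}$, it follows from \eqref{dom} and \eqref{interp} that $|f-2\re g|_3\lesssim\rho\La^{-60/7}$. So by Corollary \ref{lip} we may replace $f$ by $2\re g$ in \eqref{diff}, at the cost of an error $O(\rho^4\La^{-6})$.

Write $G=re^{\chi+i\phi}$ with real $\chi,\phi$, and set $n=\phi'$. Since $\norm{G^{(j)}}\lesssim\rho\La^j$ for $j\le7$, we have $n=O(\La)$ and $\chi^{(7)}=O(\La^7)$. Also $\chi=O(\La^{-12})$ by \eqref{dom}. So \eqref{LK} gives $\chi'=O(\La^{-9})$ and $\chi''=O(\La^{-6})$. Hence
\begin{equation}\label{jets}
G'=inG+O(\rho\La^{-9}),\qquad G''=(in'-n^2)G+O(\rho\La^{-6}).
\end{equation}

Let $q\in\{3,4\}$. Since $g$ has class $1$, we have $g(\theta_j)=e^{2ij\delta}g(\theta)$. So $A_q^{(4)}(2\re g)$ is a homogeneous quartic polynomial in $g,g',g'',g'''$ and their conjugates. By Lemma \ref{basic}(iii), it does not change if a multiple of $e^{i\theta}$ is added to $g$. Thus it is a polynomial in $G,G',G''$ and their conjugates, which is obtained from \eqref{A4} by the substitution
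$$
g=0,\qquad g'=-iG,\qquad g''=G-iG',\qquad g'''=iG+G'-iG'' .
$$
Its component of class $0$ is its part of bidegree $(2,2)$, which we denote by $P_q(G,G',G'')$.

By the description of the monomials preceding Corollary \ref{lip}, the error terms in \eqref{jets} contribute $O(\rho^4\La^{-6})$ to $P_q$. The term $in'G$ in \eqref{jets} contributes nothing. Indeed, $G''$ enters \eqref{A4} only through $\frac16\av{f'''Y^3}$. Setting $G_j=Ge^{2ij\delta}$, we have $Y_j=2t^2\im G_j$, while the term in question adds $2n'\re G_j$ to $f'''(\theta_j)$. But $\re G_j\cdot(\im G_j)^3$ has no part of bidegree $(2,2)$. Thus
$$
P_q(G,G',G'')=P_q(G,inG,-n^2G)+O(\rho^4\La^{-6}).
$$
The right hand side is computed by Lemma \ref{wave} with $z=G/(1-n)$, and by continuity if $n=1$. Using that $|G|=r(1+O(\La^{-12}))$, we find that \eqref{diff} takes the form
$$
\tfrac32-n^2-\tfrac19(7n+10)={\rm const}+O(\La^{-6}).
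$$
In other words, $\osc\,(n+\frac7{18})^2\lesssim\La^{-6}$.

Any continuous real function $F$ on the circle satisfies $\osc F\le2\sqrt{\osc F^2}$, as one sees by considering separately the cases when $F$ has and does not have a zero. Hence $n=m+O(\La^{-3})$, where $m=O(\La)$ is the mean value of $n$. This mean value is the winding number of $G$. Since $G$ has class $1$, it is an integer congruent to $1$ modulo $12$. Integrating, we get $G=c_0e^{im\theta}+O(\rho\La^{-3})$ with $|c_0|=r$. As $G=Lg$ does not contain the harmonic $e^{i\theta}$, we have $m\ne1$. By \eqref{Linv}, the statement holds with $c=c_0/(1-m)$.

{\it Case II.} Now \eqref{dom} and \eqref{E3} show that both $|g+ig'|^2$ and $|g-ig'|^2$ are constant up to $O(\rho^4\La^2)$. Let $N=|g|^2$ and $K=\im(\ol gg')$. Since $|g\pm ig'|^2=N+|g'|^2\mp2K$, there are constants $N_0,K_0=O(\rho^2)$ such that
$$
N+|g'|^2=2N_0+O(\rho^4\La^2),\qquad K=K_0+O(\rho^4\La^2).
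$$
Substitute this into the identity $\frac14(N')^2+K^2=N|g'|^2$. We find that $Z=N-N_0$ satisfies
\begin{equation}\label{oscillator}
\tfrac14(Z')^2+Z^2={\rm const}+O(\rho^6\La^2).
\end{equation}
Comparing \eqref{oscillator} at an arbitrary point and at a maximum point of $Z^2$, we get
$$
\tfrac14(Z')^2\le\norm Z^2-Z^2+O(\rho^6\La^2).
$$

We claim that $\norm{Z'}\lesssim\rho^3\La$. If $Z$ has no zeros, then $Z'$ vanishes at both the maximum and the minimum of $Z^2$. So $\osc Z^2\lesssim\rho^6\La^2$ by \eqref{oscillator}, and the claim follows. If $Z$ has a zero, then $\norm Z\le\frac\pi{12}\norm{Z'}$, because $Z$ has period $\pi/6$. The claim follows again, since $(\frac\pi{12})^2<\frac14$.

We have $\norm{g'}\asymp\rho$ and $\norm{g''}\lesssim\rho\La$, so $\norm g\gtrsim\rho/\La$ by \eqref{LK}. By the claim,
$$
N=\norm g^2\big(1+O(\rho\La^3)\big),\qquad N'/N=O(\rho\La^3),\qquad |K/N|\le|g'/g|\lesssim\La .
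$$
Therefore
$$
\frac{g'}g=\frac{\frac12N'+iK}{N}={\rm const}+O(\rho\La^4).
$$
The mean value of $g'/g$ is $im$, where $m=O(\La)$ is the winding number of $g$. Since $g$ has class $5$, we have $m\equiv5\pmod{12}$. As $\rho\La^4\le\La^{-3}$, we obtain $g'/g=im+O(\La^{-3})$. Hence $g=z(1+O(\La^{-3}))$ and $g'=z'(1+O(\La^{-3}))$, where $z=g(0)e^{im\theta}$. This implies the statement.
\end{proof}

\subsection{The obstruction}
Let $z=ce^{im\theta}$ be as in Proposition \ref{single}. Set
$$
\gamma=\begin{cases}a(m)&\text{in Case I},\\ a(-m)&\text{in Case II},\end{cases}
\qquad\quad B=b(m)+(m-1)(3m+1)\gamma .
$$
We will see that period $3$ determines the harmonic of frequency $3m$, and that period $4$ then determines the harmonic of frequency $5m$, which is proportional to $B$. The interaction of the latter with $z$ produces a term of frequency $6m$ in $A_3$ that nothing can cancel.

\begin{proposition}\label{small}
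We have $B=o(m^4)$.
\end{proposition}

\begin{proof}
We have $|z|_8\lesssim\rho$ and $|f-2\re z|_1\lesssim\rho\La^{-3}$. So $|f-2\re z|_3\lesssim\rho\La^{-15/7}=o(\rho\La^{-2})$ by \eqref{interp}. By Corollary \ref{lip}, replacing $f$ by $2\re z$ changes $A_3^{(3)}$ by $o(\rho^3)$ in $C^1$, and changes $A_q^{(4)}$ by $o(\rho^4)$. Now apply Lemma \ref{wave} with $n=m$; in Case II with $q=3$, apply it to $\ol z$ with $n=-m$. We get
\begin{gather*}
|A_3^{(3)}-2\gamma\re z^3|_1=o(\rho^3),\qquad A_3^{(4)}={\rm const}+o(\rho^4),\\
A_4^{(4)}={\rm const}+2b(m)\re z^4+o(\rho^4).
\end{gather*}

In both cases $\ol z^3$ has class $-3m\equiv9$. So \eqref{E1} gives $|w+\gamma\ol z^3|_1=o(\rho^3)$, and
\begin{equation}\label{W}
W:=Lw=-(3m+1)\gamma\,\ol z^3+o(\rho^3).
\end{equation}

Next, let $H=Lg_*$. In both cases the functions $G,H,W$ have classes $m$, $5m$, $-3m$. So the component of class $4m$ of \eqref{E2} is
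$$
H\ol G+G\ol W+W\ol H+b(m)z^4=o(\rho^4).
$$
Here $H,W=O(\rho^3\La^2)$ and $G=(1-m)z+O(\rho\La^{-3})$. Thus we may drop $W\ol H$ and replace $G$ by $(1-m)z$. Using \eqref{W}, we obtain $(1-m)\ol zH+Bz^4=o(\rho^4)$. Since $|(1-m)z|\asymp\rho$, it follows from \eqref{Linv} that
\begin{equation}\label{fifth}
|g_*-\beta z^5|_1=o(\rho^3),\qquad\text{where }\ \beta=\frac{B}{(m-1)(1-5m)|c|^2}.
\end{equation}

Finally, the component of class $6$ of \eqref{E3} is
$$
2\re\big((u+iu')(v-iv')\big)=o(\rho^4).
$$
As before, we may replace $g$ by $z$ in this relation, because $|g_*|_1\lesssim\rho^3\La^2$. By \eqref{fifth} we may then replace $g_*$ by $\beta z^5$. The product $(u+iu')(v-iv')$ becomes $(1-m)(1+5m)\beta z^6$ in Case I, and $(1-5m)(1+m)\beta z^6$ in Case II. Since $\max\re z^6=|c|^6$ and $|m|\ge5$, we conclude that $m^2|\beta||c|^6=o(\rho^4)$, i.e., $|B||c|^4=o(\rho^4)$. As $|mc|\asymp\rho$, this is the required statement.
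\end{proof}

\begin{lemma}\label{large}
We have $|B|\gtrsim m^4$.
\end{lemma}

\begin{proof}
In Case I,
$$
54B=(m-1)^4\big(9(6-4m-m^2)+(3m+1)(3m+10)\big)=(m-1)^4(64-3m).
$$
Here $m\ne1$, and $|64-3m|\ge1$ since $m$ is an integer. In Case II,
\begin{align*}
54B&=(m-1)\big(9(m-1)^3(6-4m-m^2)+(m+1)^3(3m+1)(3m-10)\big)\\
&=-(m-1)(9m^4-71m^3+363m^2-141m+64).
\end{align*}
The last factor equals $m^2(9m^2-71m+150)+(213m^2-141m+64)$. Both quadratic polynomials here have negative discriminant, so this factor is $\gtrsim m^4$.
\end{proof}

Proposition \ref{small} contradicts Lemma \ref{large}. This completes the proof of Theorem \ref{main}.

\section{Sharpness}

\subsection{The exponent}
The exponent in Theorem \ref{main} tends to $4$ as $k\to\infty$. This limit cannot be improved.

\begin{proposition}\label{four}
The tables with $h=1+2\varepsilon\cos5\theta-40\varepsilon^3\cos15\theta$ satisfy $\Delta_2=0$ and $\Delta_3,\Delta_4=O(\varepsilon^4)$ as $\varepsilon\to0$.
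\end{proposition}

\begin{proof}
All harmonics of $f$ are odd, so $A_2=0$ and $A_4$ is even in $\varepsilon$. By Lemma \ref{coeffs}, the coefficients of $\varepsilon$ and $\varepsilon^2$ in $A_3$ and $A_4$ are constant. By Lemma \ref{wave}, the coefficient of $\varepsilon^3$ in $A_3$ is $(2a(-5)-40)\cos15\theta=0$.
\end{proof}

\subsection{Two periods}
Non-circular ellipses near the disk have $\Delta_3=\Delta_4=0$, so $\Delta_2$ cannot be omitted from Theorem \ref{main}. The next proposition shows that neither can $\Delta_3$ or $\Delta_4$, whatever the exponent.

\begin{proposition}\label{pairs}
Let $q\in\{3,4\}$. There are real trigonometric polynomials $f_1=2\cos5\theta$, $f_3,f_5,\dots$, all of whose harmonics are odd multiples of $5$, such that for every $l\ge1$ the tables with
$$
h=1+\varepsilon f_1+\varepsilon^3f_3+\dots+\varepsilon^{2l-1}f_{2l-1}
$$
satisfy $\Delta_2=0$ and $\Delta_q=O(\varepsilon^{2l+1})$ as $\varepsilon\to0$.
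\end{proposition}

\begin{proof}
For any $h$ of this form we have $A_2=0$. Let $C_j$ be the coefficient of $\varepsilon^j$ in $A_q$. It is a real trigonometric polynomial. Since $A_q$ has period $2\pi/q$ and commutes with shifts, the harmonics of $C_j$ are divisible by $5q$ and have the parity of $j$. We show by induction on $l$ that $C_1,\dots,C_{2l}$ can be made constant. For $l=1$ this follows from Lemma \ref{coeffs}.

Suppose that $f_1,\dots,f_{2l-1}$ have been chosen. Let $z=e^{\pm5i\theta}$, with the sign such that $\pm5\equiv1\pmod q$. Let us look for $f_{2l+1}$ in the form $p_0+2\re p_1$, where $p_0$ is real and the harmonics of $p_s$ are congruent to $s$ modulo $q$. By Lemma \ref{coeffs}, adding $\varepsilon^{2l+1}f_{2l+1}$ to $h$ does not change $C_1,\dots,C_{2l}$, adds $p_0$ to $C_{2l+1}$, and adds $2t^2\re(\ol{Lz}\cdot Lp_1)$ to $C_{2l+2}$. So it suffices to take
$$
p_0=-C_{2l+1},\qquad Lp_1=-\frac{C_{2l+2}}{2t^2\,\ol{Lz}} .
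$$
The harmonics on the right hand side of the second equation are odd multiples of $5$ congruent to $1$ modulo $q$. In particular, none of them equals $1$, so this equation has a solution of the required form.
\end{proof}

\begin{remark}\label{kk}
For a deformation $h=1+\varepsilon f_1+\dots$ preserving the $1/2$- and $1/3$-caustics, the second order condition says that $|Lg|$ is constant, where $g$ is the sum of the harmonics of $f_1$ congruent to $1$ modulo $6$. This condition was found in the preprint \cite{KK}, where it is used to assert that all such analytic deformations are trivial. That deduction relies on the claim that an analytic periodic function of constant modulus on $\R$ is constant, which fails for $e^{i\theta}$. Proposition \ref{pairs} shows that these two caustics give no obstruction of any finite order in the direction $f_1=2\cos5\theta$. Our proofs do not use the results of \cite{KK}.
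\end{remark}

\end{document}
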